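\documentclass[11pt,reqno]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumerate}

\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defi}[thm]{Definition}

\newcommand{\R}{\mathbb R}
\newcommand{\eps}{\varepsilon}
\newcommand{\les}{\lesssim}
\newcommand{\jap}[1]{\langle #1\rangle}
\newcommand{\calL}{\mathcal L}
\newcommand{\calE}{\mathcal E}
\newcommand{\calK}{\mathcal K}
\newcommand{\calM}{\mathcal M}
\newcommand{\calQ}{\mathcal Q}
\newcommand{\calR}{\mathcal R}
\newcommand{\calW}{\mathcal W}
\newcommand{\bfN}{\mathbf N}
\newcommand{\bfG}{\mathbf G}
\newcommand{\sfR}{\mathsf R}
\newcommand{\sfP}{\mathsf P}
\newcommand{\fm}{\mathfrak m}
\newcommand{\fz}{\mathfrak z}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
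\DeclareMathOperator{\dv}{div}

\begin{document}

\title[Asymptotic stability of the degree-one vortex]{Asymptotic stability and scattering for the degree-one \\ Gross-Pitaevskii vortex without symmetry}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the Ginzburg-Landau vortex of degree one is asymptotically stable under the planar Gross-Pitaevskii flow, for small, smooth and localized perturbations with no symmetry. The solution converges uniformly on $\R^2$ to a fixed translate of the vortex at the rate $t^{-\frac23+\eta}$. Its density and current scatter to a free Bogoliubov wave in the energy norm at the same rate. The proof rests on a limiting absorption principle that is uniform in the angular mode and in the energy, and on a normal form that removes the quadratic interactions up to a null form.
\end{abstract}

\maketitle
\tableofcontents

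\section{Introduction}

The simplest topologically non-trivial solution of the Ginzburg-Landau equation $\Delta\Psi+(1-|\Psi|^2)\Psi=0$ on $\R^2$ is the degree-one vortex $V(x)=\rho(r)e^{i\theta}$. Its profile is the odd smooth function determined by
\begin{equation}\label{eq:rho}
\rho''+\frac{\rho'}{r}-\frac{\rho}{r^2}+(1-\rho^2)\rho=0,\qquad \rho(0)=0,\qquad\rho(\infty)=1,\qquad \rho'>0 .
\end{equation}
One has $\rho=1-\frac1{2r^2}+O(r^{-4})$ as $r\to\infty$, and this expansion may be differentiated, see \cite{CEQ,HH}. The vortex is an equilibrium of the Gross-Pitaevskii equation
\begin{equation}\label{eq:GP}
i\partial_t\Psi+\Delta\Psi+(1-|\Psi|^2)\Psi=0,\qquad (t,x)\in\R\times\R^2 .
\end{equation}
Gravejat, Pacherie and Smets \cite{GPS} proved that it is orbitally stable. They left open whether it is asymptotically stable, and even whether its center stays bounded. With the asymptotic stability problem in view, L\"uhrmann, Schlag and Shahshahani \cite{LSS} and Collot, Germain and Pacherie \cite{CGP} analyzed the linearized flow for equivariant perturbations. In this paper we solve the nonlinear problem for localized perturbations, without assuming equivariance.

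\subsection{The Gross-Pitaevskii equation near the degree-one vortex}

Linearizing \eqref{eq:GP} at $V$ gives $\partial_tw=\calL w$, where
\[
\calL=-iS,\qquad Sw=-\Delta w-(1-\rho^2)w+2\Re(\overline Vw)V .
\]
The symmetries of \eqref{eq:GP} produce the space of zero modes $\calK=\operatorname{span}_\R\{iV,\partial_1V,\partial_2V\}$, no non-zero element of which is in $L^2$. Away from the origin,
\begin{equation}\label{eq:LW}
\begin{gathered}
\calL(Vh)=V(\calL_0h+\calW h),\qquad \calL_0h=i(\Delta h-2\Re h),\\
\calW h=2i\frac{\rho'}{\rho}\partial_rh-\frac2{r^2}\partial_\theta h+2i(1-\rho^2)\Re h .
\end{gathered}
\end{equation}
A \emph{free Bogoliubov wave} is a solution of $\partial_th=\calL_0h$ with $\Re h\in H^1$ and $\nabla\Im h\in L^2$. Set
\[
\jap\nabla=(2-\Delta)^{\frac12},\qquad \fz(h)=\jap\nabla\Re h+i|\nabla|\Im h,\qquad H=\omega(|\nabla|),\qquad \omega(k)=k\sqrt{2+k^2}.
\]
Then $\fz(\calL_0h)=-iH\fz(h)$. We write $j(\Psi)=\Im(\overline\Psi\nabla\Psi)$ for the current.

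\subsection{Main result}

\begin{thm}\label{thm:main}
For every $\eta>0$ there exist $M\in\mathbb N$ and $\delta_0,C>0$ with the following property. Let $u_0:\R^2\to\mathbb C$ be a Schwartz function with
\[
\delta:=\sum_{|\alpha|\le M}\|\jap x^M\partial^\alpha u_0\|_{L^2}\le\delta_0 ,
\]
and let $\Psi$ be the solution of \eqref{eq:GP} with $\Psi(0)=V+u_0$. Then there exist $y_\infty\in\R^2$ with $|y_\infty|\le C\delta$ and a free Bogoliubov wave $h_+$ such that, with $V_\infty=V(\cdot-y_\infty)$, the following hold for all $t\ge0$.
\begin{enumerate}[(i)]
\item The solution converges uniformly to the translated vortex:
\[
\|\Psi(t)-V_\infty\|_{L^\infty(\R^2)}\le C\delta\jap t^{-\frac23+\eta}.
\]
\item The radiation scatters:
\[
\bigl\||\Psi(t)|^2-|V_\infty|^2-2\Re h_+(t)\bigr\|_{H^1}+\bigl\|j(\Psi(t))-j(V_\infty)-\nabla\Im h_+(t)\bigr\|_{L^2}\le C\delta\jap t^{-\frac23+\eta}.
\]
\end{enumerate}
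\end{thm}

In particular $\sup_{t\ge0}\|\Psi(t)-V\|_{L^\infty}\les\delta$. Thus, for these data, the vortex is stable as a stationary solution and not only modulo symmetries. The decay rate obtained in \cite{CGP} for the linearized equivariant flow is $t^{-\frac23}$, and (i) recovers it up to the loss $\eta$. We do not remove this loss, and we do not optimize $M$. Smallness in the energy space alone is not expected to imply scattering, since in the plane \eqref{eq:GP} has traveling waves of arbitrarily small energy \cite{BGS}.

\subsection{Proof ideas and discussion}

\subsubsection{The linearized operator}
We do not construct a distorted Fourier transform. The only dispersive information we use about $\calL$ is an integrated local energy decay estimate, Proposition~\ref{prop:LED}. It is stated in the energy space modulo $\calK$, where the $L^2$ growth discovered in \cite{LSS} does not occur. Its proof requires the absence of embedded eigenvalues in every angular mode $m$. For $m\ne0$ the coupling $\lambda-2mr^{-2}$ between the two components can change sign. Where the coupling is positive, the decaying solution keeps its sign. Where it is negative, the quadratic form is non-negative. Together these two facts make a certain flux monotone on the whole half-line.

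\subsubsection{A normal form modulo a null form}
The nonlinearity is quadratic, free waves decay no faster than $t^{-1}$, and $\omega$ has a hypersurface of three-wave resonances. However, resonant triples with non-zero frequencies are never collinear. The identity \eqref{eq:key} expresses this algebraically. It splits every quadratic term into a part that a normal form removes and a multiple of the null form $\partial_1f\partial_2g-\partial_2f\partial_1g$. The null form gains a factor $r^{-1}$ at the cost of one angular derivative. At low frequencies we use this splitting only after the time $(kk_1k_2)^{-1}$, where $k,k_1,k_2$ are the sizes of the three frequencies.

\subsubsection{Coupling the core to the radiation}
We propagate the radiation with the free flow and treat $\calW$ as a source. This source is integrable in time if the local energy norm, taken in $L^2$ over $t\simeq T$, decays faster than $T^{-\frac12}$. We obtain $T^{-\frac23+}$ by applying Proposition~\ref{prop:LED} to the solution cut off to $t\simeq T$, after subtracting a free parametrix. The error made by the cut-off is a commutator with the free Duhamel operator.

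\subsubsection{Derivative losses}
Each step above loses a fixed number of derivatives. We recover them by interpolation with an energy estimate of very high order that grows at most linearly in time. That estimate needs the sharp decay $t^{-1}$, in a time-averaged sense, for the gradients of the density and the velocity.

\subsection{References}

The linear stability of $V$ was studied in \cite{Mir,WX,dPFK}. Our proof of coercivity follows \cite{dPFK}. Embedded eigenvalues were excluded in the equivariant class in \cite{CGP}. The sign of the decaying solution is also used to exclude them for focusing ground states, see \cite{Kim} and the references there.

Near the constant state, scattering in three dimensions was proved in \cite{GNT09,GHN}, and the planar final-state problem was solved in \cite{GNT07}. These works use normal forms, and \cite{GHN} uses angular regularity. Energy estimates in hydrodynamic variables are combined with dispersive estimates in \cite{AH}, in dimensions three and higher. On the line, asymptotic stability of the black soliton is due to \cite{GS}.

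The closest nonlinear result for vortices is \cite{LPPSS}, which treats equivariant perturbations in the self-dual abelian Higgs model. There, too, the normal form is carried out for the flat flow, and local energy decay connects it to the flow with potential. Normal forms and null forms go back to \cite{Sh} and \cite{Kl}. The use of many rotation vector fields in a planar quadratic problem appears in \cite{DIPP}. Our ansatz, additive in the core and exponential outside, is a variant of the one in \cite{dPKM}. We also use the multiplier method of \cite{Mor} and the proof of local smoothing from \cite{KPV}.

\subsection{Organization of the paper}

Section~\ref{sec:spec} contains the linear theory. Section~\ref{sec:mod} introduces the modulation parameters and the radiation field. We prove the decay estimates in Section~\ref{sec:decay}, the energy estimates in Section~\ref{sec:energy}, and Theorem~\ref{thm:main} in Section~\ref{sec:proof}. Appendix~\ref{app:free} collects estimates for the free flow and is independent of the rest.

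\subsection{Notation and conventions}

We write $B_R=\{|x|<R\}$. The radial cut-off $\chi$ equals $1$ on $B_1$, vanishes outside $B_2$ and takes values in $[0,1]$. We set $\chi^c=1-\chi$. The pairing $\langle\cdot,\cdot\rangle$ is the real $L^2$ inner product, or its Hermitian extension after complexification. The Pauli matrices are denoted by $\sigma_j$.

Let $\Gamma=(\partial_t,\partial_1,\partial_2,\Omega)$ with $\Omega=\partial_\theta$. On perturbations $w$ of $V$ we let $\Omega$ act as $\partial_\theta-i$, so that $\Omega(Vh)=V\Omega h$ and $\Omega$ commutes with $\calL$. Define the pointwise quantities
\[
[h]_n=\sum_{|\alpha|\le n}|\Gamma^\alpha(\Re h,\nabla h)|,\qquad |w|_n=\mathbf 1_{B_4}\sum_{|\alpha|\le n}|\Gamma^\alpha(w,\nabla w)|+[\chi^cw/V]_n .
\]
We write $|w|_{n,i}$ when up to $i$ further spatial derivatives are allowed. Note that
\begin{equation}\label{eq:W}
[\calW h]_n\les r^{-2}[h]_{n+1}\qquad\text{for }r\ge1 .
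\end{equation}
Set $\|w\|_s=\|\jap x^s|w|_0\|_{L^2}$ and
\[
X=\{w:\|w\|_0<\infty\},\qquad X^\perp=\{w\in X:\langle w,\chi(2\cdot)e\rangle=0\text{ for all }e\in\calK\}.
\]
Elements of $\calK$ have finite $\|\cdot\|_{3/4}$ norm, and $X=X^\perp\oplus\calK$. We let $\Pi$ be the corresponding projection onto $X^\perp$.

The letter $k$ denotes a dyadic frequency, and $P_k$ is a radial Littlewood-Paley projection. The class $\calM_k$ consists of the symbols supported in $|\xi|\simeq k$ with $|\partial^\alpha M|\les_\alpha k^{-|\alpha|}$. Estimates depend on finitely many of these constants. We write $\sfR$ for any, possibly matrix-valued, Fourier multiplier whose symbol satisfies $|\partial^\alpha\sfR|\les_\alpha|\xi|^{-|\alpha|}$. Finally,
\[
\calR F(t)=\int_0^te^{-i(t-s)H}F(s)\,ds .
\]

\section{Spectral Properties of the Linearized Operator}\label{sec:spec}

\subsection{Basics}

Let $\calE(w)=\langle Sw,w\rangle$ for $w\in C_c^\infty$. If $w=Vh$ with $h=h_1+ih_2$, the density of $\calE$ equals
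\begin{equation}\label{eq:density}
\rho^2|\nabla h|^2+2\rho^4h_1^2+4\rho^2h_1\nabla\theta\cdot\nabla h_2
\end{equation}
plus the divergence of $\rho\nabla\rho\,|h|^2-2\rho^2h_1h_2\nabla\theta$. We use \eqref{eq:density} outside a large ball. This shows that $\calE$ extends continuously to $X$, in which $C_c^\infty$ is dense, and that
\begin{equation}\label{eq:garding}
\calE(w)\ge c\|w\|_0^2-C\|w\|_{L^2(B_{R_0})}^2
\end{equation}
for some $R_0$. The associated bilinear form vanishes on $\calK\times X$.

Write $w=e^{i\theta}(w_1+iw_2)$ and complexify. In the mode $(w_1,w_2)=(U_1(r),iU_2(r))e^{im\theta}$, the operators $S$ and $\calL$ act on $U=(U_1,U_2)^t$ as $S_m$ and $i\sigma_1S_m$, where
\[
S_m=-\partial_r^2-\frac1r\partial_r+\frac{(m-\sigma_1)^2}{r^2}+\begin{bmatrix}3\rho^2-1&0\\0&\rho^2-1\end{bmatrix}.
\]
By Hardy's inequality, uniformly in $m$,
\begin{equation}\label{eq:modenorm}
\|U\|_{-3/4}^2\simeq\int_0^\infty\jap r^{-\frac32}\Bigl(|U'|^2+\frac{|(m-\sigma_1)U|^2}{r^2}+|U_1|^2+\frac{|U|^2}{\jap r^2}\Bigr)r\,dr .
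\end{equation}

For $m\neq0$ put $(\psi_1,\psi_2)=(\rho',\rho/r)$ and $p_j=r^{-2}\bigl((m^2-1)\psi_j^2+2\psi_1\psi_2\bigr)$. For $m=0$ put $\psi_1=\psi_2=\rho$, $p_1=2\rho^4$ and $p_2=0$. In both cases
\begin{equation}\label{eq:p1p2}
p_1,p_2\ge0,\qquad p_1p_2\ge(2mr^{-2}\psi_1\psi_2)^2 .
\end{equation}
Indeed, for $m\neq0$ we have $p_1p_2\ge(m^2+1)^2r^{-4}\psi_1^2\psi_2^2$. Let $U_j=\psi_jY_j$ and $\mu(r)=\lambda-2mr^{-2}$. Using \eqref{eq:rho} and its derivative, we find for $\{j,j'\}=\{1,2\}$ that
\begin{equation}\label{eq:ground}
\psi_j\bigl((S_m+\lambda\sigma_1)U\bigr)_j=-\frac1r\bigl(r\psi_j^2Y_j'\bigr)'+p_jY_j+\mu\psi_1\psi_2Y_{j'} .
\end{equation}

\begin{lemma}\label{lem:coerc}
One has $\calE(w)\simeq\|\Pi w\|_0^2$ on $X$.
\end{lemma}

\begin{proof}
Take $\lambda=0$ in \eqref{eq:ground} and integrate by parts. By density and Fatou's lemma, in each mode $\calE$ dominates the integral of
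\[
\psi_1^2|Y_1'|^2+\psi_2^2|Y_2'|^2+p_1|Y_1|^2+p_2|Y_2|^2-4mr^{-2}\psi_1\psi_2\Re(Y_1\overline{Y_2}).
\]
This expression is non-negative by \eqref{eq:p1p2}. A non-zero $Y$ makes it vanish identically only if $Y$ is constant and either $m=\pm1$ and $Y_1=\pm Y_2$, or $m=0$ and $Y_1=0$. Hence $\calE\ge0$ with null space $\calK$. The claim follows from \eqref{eq:garding} and Rellich's theorem.
\end{proof}

\begin{lemma}\label{lem:ell}
Let $s\in\{0,-\frac34\}$ and $n\ge1$. If $w(t)\in X^\perp$ and $(\partial_t-\calL)w-F\in\calK$, then at each time
\[
\bigl\|\jap x^s(|w|_n+|w|_{n-1,2})\bigr\|_{L^2}\les\sum_{j+l\le n}\|\partial_t^j\Omega^lw\|_s+\bigl\|\jap x^s|F|_{n-1}\bigr\|_{L^2}.
\]
\end{lemma}

\begin{proof}
Testing the equation against $\chi(2\cdot)\calK$ bounds its $\calK$-component by $\|w\|_s+\|F\|_s$. On $B_5$ the equation expresses $\Delta w$ through $\partial_tw$, $F$ and $w$. For $r\ge1$ it does the same for $\Delta h$, where $h=w/V$, and by \eqref{eq:LW} the lower order terms involve only $\Re h$ and $\nabla h$. Elliptic regularity therefore trades two spatial derivatives for one time derivative, or for one occurrence of $F$. The claim follows by induction on the number of spatial derivatives.
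\end{proof}

\subsection{Absence of embedded eigenvalues}

\begin{lemma}\label{lem:embedded}
Let $\lambda\in\R\setminus\{0\}$ and $m\in\mathbb Z$. Let $U$ be the $m$-th mode of a smooth function on $\R^2$. If $(S_m+\lambda\sigma_1)U=0$ and $R^{-1}\int_R^{2R}|U'|^2r\,dr\to0$ as $R\to\infty$, then $U=0$.
\end{lemma}

\begin{proof}
By the symmetry $(m,\lambda,U_2)\mapsto(-m,-\lambda,-U_2)$ we may assume $\lambda>0$. The function $r^{\frac12}U$ solves $f''=(A+O(r^{-2}))f$ with $A=\left[\begin{smallmatrix}2&\lambda\\\lambda&0\end{smallmatrix}\right]$. This matrix has one negative eigenvalue and one positive eigenvalue $\nu^2$. The latter has an eigenvector $e_+$ with positive entries.

By Levinson's theorem \cite[Chapter 3, Theorem 8.1]{CL}, an integrable perturbation of a constant system with simple eigenvalues has a fundamental system asymptotic to the unperturbed one. The hypothesis excludes the growing and the two oscillatory solutions. So if $U\neq0$, we may assume that $U$ is real and
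\[
(U,U')=r^{-\frac12}e^{-\nu r}\bigl((e_+,-\nu e_+)+o(1)\bigr).
\]
Then $Y_j>0$ and $Y_j'<0$ for large $r$.

Let $r_0=(2m/\lambda)^{\frac12}$ if $m>0$, and $r_0=0$ otherwise. On $(r_0,\infty)$ we have $\mu>0$. By \eqref{eq:ground}, $r\psi_j^2Y_j'$ is increasing there as long as $Y_1,Y_2>0$. Hence the inequalities $Y_j>0$ and $Y_j'<0$ persist on all of $(r_0,\infty)$. The flux $J=r\sum_j\psi_j^2Y_jY_j'$ satisfies
\[
r^{-1}J'=\sum_j\bigl(\psi_j^2(Y_j')^2+p_jY_j^2\bigr)+2\mu\psi_1\psi_2Y_1Y_2 .
\]
This is positive on $(r_0,\infty)$. On $(0,r_0)$ we have $|\mu|\le2mr^{-2}$, so it is non-negative by \eqref{eq:p1p2}. But $J(\infty)=0$, and $J(0+)=0$ by smoothness at the origin. This is a contradiction.
\end{proof}

\subsection{The limiting absorption principle}

\begin{prop}\label{prop:LED}
Let $w$ be smooth, with $|w|_n\in L^\infty([0,T];L^2)$ for all $n$, and suppose $w$ vanishes near $t=0$. If $w(t)\in X^\perp$ and $(\partial_t-\calL)w-F\in\calK$ on $[0,T]$, then for all $n\ge0$, uniformly in $T$,
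\[
\bigl\|\jap x^{-\frac34}|w|_n\bigr\|_{L^2([0,T]\times\R^2)}\les_n\bigl\|\jap x^{\frac34}|F|_n\bigr\|_{L^2([0,T]\times\R^2)} .
\]
\end{prop}

\begin{proof}
\emph{Step 1: reduction to a resolvent bound.} We commute with $\partial_t$ and $\Omega$ and use Lemma~\ref{lem:ell} to reduce to $n=0$. By Lemma~\ref{lem:coerc} and the identity $\frac d{dt}\calE(w)=2\calE(F,w)$, the solution $w$ is determined by $F$ and depends continuously on it. If $\|F\|_{3/4}<\infty$, then $\Im(F/V)$ has a limit at infinity in the mean, which we remove by subtracting a multiple of $iV$. By density we may therefore take $F\in C_c^\infty((0,\infty)\times\R^2)$.

Then $w=\Pi\tilde w$, where $\tilde w$ is the $H^\infty$ solution of $(\partial_t-\calL)\tilde w=F$ with zero data. Since $w$ is bounded in $X$ and $\calL:X\to H^{-1}$ annihilates $\calK$, the function $\tilde w$ grows at most linearly in $H^{-1}$. Its Fourier-Laplace transform thus exists for $\Im\lambda>0$, and lies in $H^\infty$ by ellipticity. By Plancherel's theorem it suffices to show that
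\begin{equation}\label{eq:LAP}
\|\Pi U\|_{-3/4}\les\|F\|_{3/4}\qquad\text{if}\quad(\sigma_1S_m+\lambda)U=F,\quad U\in H^\infty,\quad F\in C_c^\infty,
\end{equation}
uniformly in $m\in\mathbb Z$ and $\Im\lambda>0$.

Suppose this fails. Then along a sequence, whose index we suppress, $\|\Pi U\|_{-3/4}=1$ and $\|F\|_{3/4}\to0$. Hardy's inequality gives $\|\jap r^{-\frac14}F\|_{L^2}\les\|F\|_{3/4}$. Pairing the equation with $S_mU$ and taking imaginary parts yields
\[
\Im\lambda\,\|\Pi U\|_0^2\les|\calE(F,\Pi U)|\les\|F\|_{3/4}\to0 .
\]
In particular $\Im\lambda\to0$. Write $U=\Pi U+e$ with $e\in\calK$, so that $e=0$ unless $|m|\le1$. Testing the equation against $\chi(2\cdot)\calK$ shows that $\lambda e$ is bounded.

\smallskip
\emph{Step 2: a Morawetz identity.} In this step we assume that $|m|\ge2$ or $|\lambda|\gtrsim1$. Then $\|U\|_{-3/4}\les1$ and $\Im\lambda\,\|U\|_0^2\to0$. If $|\lambda|\gtrsim1$, pairing the equation with $\jap r^{-\frac32}U$ gives
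\begin{equation}\label{eq:L2lambda}
\|\jap r^{-\frac34}U\|_{L^2}\les|\lambda|^{-\frac12}.
\end{equation}
In either case $\|\jap r^{-1}U\|_{L^2}\les1+\|U\|_0$.

Let $f$ be smooth, odd and bounded, with $|f'|\les\jap r^{-1}$. Put $\mathcal DU=fU'+\frac12(f'+f/r)U$, which is skew-adjoint. Pairing $(S_m+\lambda\sigma_1)U=\sigma_1F$ with $\mathcal DU$ gives
\begin{equation}\label{eq:mor}
\int_0^\infty\Bigl(f'|U'|^2+\frac f{r^3}|(m-\sigma_1)U|^2-\frac14\Delta\Bigl(f'+\frac fr\Bigr)|U|^2-f\rho\rho'\bigl(3|U_1|^2+|U_2|^2\bigr)\Bigr)r\,dr\to0 .
\end{equation}
To see this, note that $\sigma_1$ pairs first components with second components, and move $\mathcal D$ onto the second component in each term. The terms with $F$ and $\Im\lambda$ are then bounded by
\[
\|F\|_{3/4}\|U\|_{-3/4}+\Im\lambda\,\|U\|_0(1+\|U\|_0)\to0 .
\]

\smallskip
\emph{Step 3: $m$ and $\lambda$ are bounded.} Take $f'=\jap r^{-\frac32}$ in \eqref{eq:mor}. Then
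\[
\int_0^\infty\jap r^{-\frac32}\Bigl(|U'|^2+\jap r^{\frac12}\frac{|(m-\sigma_1)U|^2}{r^2}\Bigr)r\,dr\les\|\jap r^{-\frac32}U\|_{L^2}^2+o(1).
\]
If $|\lambda|\to\infty$, then \eqref{eq:L2lambda} and \eqref{eq:modenorm} give $\|U\|_{-3/4}\to0$, a contradiction.

If $|m|\to\infty$, the right-hand side is absorbed. Hence every term in \eqref{eq:modenorm} tends to zero, except possibly the one with $|U_1|^2$. For that term we pair the equation with $\jap r^{-\frac32}\sigma_3U$ and take real parts. As $\sigma_3\sigma_1$ is antisymmetric, $\Re\lambda$ drops out, and $\Im\lambda$ contributes $O(\Im\lambda\,\|U\|_0^2)$. We obtain $\|\jap r^{-\frac34}\rho U_1\|_{L^2}\to0$, which is again a contradiction.

\smallskip
\emph{Step 4: a non-zero limit.} We may now assume that $m$ is fixed, that $\lambda\to\lambda_*\in\R$, and that $-\lambda e\to e_*\in\calK$. The proof of Lemma~\ref{lem:ell} shows that $\jap x^{-\frac34}|\Pi U|_{0,2}$ is bounded in $L^2$. So along a subsequence $\Pi U\to W$ in $H^2_{\rm loc}$. The limit satisfies the orthogonality conditions, $\|W\|_{-3/4}\le1$, and
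\[
(\sigma_1S_m+\lambda_*)W=e_* .
\]
Suppose $W=0$. Then $e_*=0$. The function $h=\chi^c\Pi U/V$ solves the free resolvent equation, with a source made of $F$, $\lambda e$, $\calW h$ and compactly supported terms. By \eqref{eq:W}, and because $\frac34-2<-\frac34$, this source tends to zero in the norm $\|\jap x^{\frac34}[\,\cdot\,]_0\|_{L^2}$. Lemma~\ref{lem:freeL2}(b) then gives $\|\Pi U\|_{-3/4}\to0$, a contradiction. Hence $W\neq0$.

\smallskip
\emph{Step 5: non-zero energy.} Suppose $\lambda_*\neq0$. Then $U$ converges locally to $U_*=W-e_*/\lambda_*$, which solves the homogeneous equation. Use \eqref{eq:mor} with $f=f_0(r/R)$, where $f_0(0)=0$ and $f_0'\ge0$ is supported in $[\frac12,3]$, with $f_0'\ge1$ on $[1,2]$. Together with \eqref{eq:L2lambda} this gives
\[
R^{-1}\int_R^{2R}|U_*'|^2r\,dr\les R^{-\frac32}.
\]
By Lemma~\ref{lem:embedded}, $U_*=0$. Thus $W\in\calK$, and orthogonality forces $W=0$.

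\smallskip
\emph{Step 6: zero energy.} It remains to treat $S_mW=\sigma_1e_*$. On $r\simeq R$ we have $\|W_1\|_{L^2}\les R^{\frac34}$ and $\|W\|_{L^2}\les R^{\frac74}$.

We first show that $e_*=0$. If $m=0$, then $e_*=c(0,\rho)^t$. Testing the first equation against a bump function on $r\simeq R$ gives $|c|R^2\les R^{\frac74}$, so $c=0$. If $m=\pm1$, then $e_*=ce_0$ with $e_0=(\rho',\pm\rho/r)^t$. Testing against $\chi(r/R)e_0$ gives
\[
|c|\int_0^\infty\chi(r/R)\,2\rho\rho'\,dr\les R^{-3}\|W\|_{L^1(r\simeq R)}\les R^{-\frac14},
\]
so again $c=0$.

For $m=0$ the system $S_0W=0$ decouples. By \eqref{eq:ground} the regular solutions of the first equation have $|Y_1|$ non-decreasing, which the bound on $W_1$ excludes unless $W_1=0$. The regular solutions of the second equation are the multiples of $\rho$. So $W\in\calK$.

For $m\ne0$ there is $R_1$ such that all $U\in X$ in this mode satisfy
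\[
\calE(U)\ge\tfrac9{10}\|U/r\|_{L^2(r>R_1)}^2-C\|U\|^2_{L^2(B_{R_1})} .
\]
Let $\vartheta=\min\{1,(R/r)^{\frac78}\}$ with $R>R_1$. Then $\vartheta W\in X$, and
\[
\calE(\vartheta W)=\|\vartheta'W\|_{L^2}^2=\tfrac{49}{64}\|\vartheta W/r\|_{L^2(r>R)}^2 .
\]
Since $\frac{49}{64}<\frac9{10}$, letting $R\to\infty$ gives $W/r\in L^2(r>R_1)$. It follows that $\calE(\chi(\cdot/R)W)\to0$. Lemma~\ref{lem:coerc} now gives $W\in\calK$.

In all cases $W=0$, which contradicts Step 4.
\end{proof}

\section{Modulation and the radiation field}\label{sec:mod}

\subsection{Decomposing the solution}

The function $u=\Psi-V$ solves a semilinear Schr\"odinger equation whose nonlinearity is a polynomial with smooth bounded coefficients. By the standard local theory, $u$ is smooth in time with values in the Schwartz class for as long as $\|u\|_{L^\infty}$ is bounded. On bounded time intervals its weighted Sobolev norms of order at most $M$ are $O(\delta)$. Define
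\[
\Phi(x,\eps)=(V+\chi\eps)\exp(\chi^c\eps/V)=V+\eps+O(\eps^2),
\]
which is holomorphic in $\eps$. While $\|u\|_{L^\infty}$ is small, the implicit function theorem gives unique small and smooth $y(t)\in\R^2$, $\gamma(t)\in\R$ and $\eps(t,x)$ with
\begin{equation}\label{eq:ansatz}
\Psi(t,x+y(t))=e^{i\gamma(t)}\Phi(x,\eps(t,x)),\qquad\eps(t)\in X^\perp .
\end{equation}
We write $\ell=\chi^c\eps/V=a+i\varphi$. Thus $\Phi=V+\eps$ on $B_1$ and $\Phi=Ve^\ell$ outside $B_2$, and $\varphi+\gamma\to0$ at spatial infinity. Since $\log(V(x+y)/V(x))$ is a symbol of order $-1$ whose real part is of order $-3$, we have
\begin{equation}\label{eq:short}
|y|+|\gamma|+\jap x^2|\eps|_n\les_{n,T_0}\delta\qquad\text{for }0\le t\le T_0,
\end{equation}
provided $M$ is large in terms of $n$ and $\delta$ is small in terms of $T_0$.

Inserting \eqref{eq:ansatz} into \eqref{eq:GP} gives
\begin{equation}\label{eq:eps}
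(\partial_t-\calL)\eps=\dot y\cdot\nabla V-i\dot\gamma V+\calQ .
\end{equation}
Here $\calQ$ is a smooth function of $(x,\eps,\nabla\eps,\dot y,\dot\gamma)$, affine in $(\dot y,\dot\gamma)$, with $|\calQ|\les(|\eps|_0+|\dot y|+|\dot\gamma|)|\eps|_0$. For $r\ge2$,
\begin{equation}\label{eq:Q}
\calQ=V\bigl(i\nabla\ell\cdot\nabla\ell-i\rho^2(e^{2a}-1-2a)+\dot y\cdot\nabla\ell\bigr).
\end{equation}

\begin{lemma}\label{lem:mod}
Let $\fm_n=\sum_{j\le n}(|\partial_t^j\dot y|+|\partial_t^j\dot\gamma|)$, and suppose that $l_n:=\||\eps|_{\lfloor n/2\rfloor}\|_{L^\infty(B_1)}$ is small. Then
\[
\fm_n\les\||\eps|_n\|_{L^2(B_1)}\qquad\text{and}\qquad\fm_n\les l_n\bigl(1+\||\eps|_n\|_{L^2(B_1)}\bigr).
\]
\end{lemma}

\begin{proof}
On $B_1$ we have $\calQ=P(\eps)+\dot y\cdot\nabla\eps-i\dot\gamma\eps$, where $P$ is a polynomial with only quadratic and cubic terms. Test \eqref{eq:eps} against $\chi(2\cdot)\calK$. This expresses $(\dot y,\dot\gamma)$ as a smooth function, vanishing at zero, of finitely many moments $\langle\eps,f\rangle$ and $\langle P(\eps),f\rangle$, with $f$ smooth and supported in $\overline{B_1}$. Differentiating gives the first bound.

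It also gives the second bound, except for the terms $\partial_t^j\langle\eps,f\rangle$. In these we replace one time derivative using \eqref{eq:eps}, move the spatial derivatives onto $f$, and argue by induction on $j$.
\end{proof}

\subsection{The radiation field}

To put the continuity equation in divergence form, set $b=\frac12(e^{2a}-1)$ and $v=b+i\varphi$. From \eqref{eq:LW}, \eqref{eq:eps} and \eqref{eq:Q} we obtain on all of $\R^2$
\begin{equation}\label{eq:v}
\begin{gathered}
(\partial_t-\dot y\cdot\nabla-\calL_0)v=N(v)+g+i\chi^c\dot y\cdot\nabla\theta-i\dot\gamma,\\
N(v)=-2\dv(b\nabla\varphi)+i\bigl(\Delta(a-b)+|\nabla a|^2-|\nabla\varphi|^2\bigr).
\end{gathered}
\end{equation}
This defines $g$. For $r\ge2$ we have $g=\calW v+\dot y\cdot\nabla\rho/\rho+g'$, where $g'$ is at least quadratic and has coefficients $O(r^{-3})$. Everywhere $[g]_n\les\jap x^{-2}|\eps|_{n+2}+\jap x^{-3}\fm_n$.

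We return to the fixed frame, which removes the transport term. With $\tau_yf=f(\cdot+y)$, let
\[
z=\tau_{-y}\fz(v),\qquad Z=\tau_{-y}(b,\nabla b,\nabla\varphi).
\]
Then $z=\sfR Z$ and $Z=\sfR(z,\bar z)$, and
\begin{equation}\label{eq:z}
(\partial_t+iH)z=\bfN+\bfG,\qquad\bfN=\tau_{-y}\fz(N(v)),\qquad\bfG=\tau_{-y}\fz(g+i\chi^c\dot y\cdot\nabla\theta).
\end{equation}
We will use two structural facts. First, $\bfN$ is a sum of terms $|\nabla|\jap\nabla^2\sfR\,F(Z)$ with $F$ smooth and $F(Z)=O(|Z|^2)$. Second, $\chi^c\nabla\theta=\nabla^\perp\Delta^{-1}(-\chi'/r)$, and therefore
\begin{equation}\label{eq:G}
\bfG=\sfR\,G,\qquad\sum_{|\alpha|\le n}|\Gamma^\alpha G|\les\jap x^{-2}\tau_{-y}|\eps|_{n+2}+\jap x^{-3}\fm_n .
\end{equation}
These bounds hold as long as $|y|$, $\fm_n$ and $|\eps|_{n+2}$ are small. In that case $\tau_{\pm y}$ preserves the weights $\jap x^s$ and the vector fields $\Gamma$, up to bounded linear combinations.

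\section{Decay estimates}\label{sec:decay}

Fix a small $\kappa>0$. We write $T^{c+}$ for $T^{c+C\kappa}$ with an absolute constant $C$. Suppose that \eqref{eq:ansatz} holds on $[0,T_*]$. For $2\le T\le T_*$ let $I_T=[T/4,T]$, and for $1\le T<2$ let $I_T=[0,T]$. Mixed norms $L^pL^q$ are taken over $I_T\times\R^2$ unless a smaller spatial domain is indicated.

\begin{defi}
Property $\sfP_n(\Lambda;s,\beta,\sigma)$ holds if the following bounds are true for all $T\in[1,T_*]$, all $|\alpha|\le n$ and all $k$, where $z_k=P_k\Gamma^\alpha z$ and $\underline k=\min\{k,1\}$:
\begin{align}
\|z_k\|_{L^\infty L^2}+\underline k\,T^{\frac12}\|z_k\|_{L^2L^\infty}&\le\Lambda T^\sigma\underline k^{1-\beta},\tag{A}\label{A}\\
\|z_k\|_{L^\infty L^\infty}&\le\Lambda\underline k\,T^{-s},\tag{B}\label{B}\\
\|z_k\|_{L^\infty L^2(B_{T/20})}+\|\jap x^{-\frac12}z_k\|_{L^2L^2(B_{T/20})}&\le\Lambda T^{-s},\tag{C}\label{C}\\
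\|z_k\|_{L^\infty L^2(|x|>R)}&\le\Lambda R^{-s}\quad\text{for all }R\ge T^{1+\kappa},\tag{D}\label{D}\\
\||\eps|_n\|_{L^2L^2(B_4)}&\le\Lambda T^{-s}.\tag{E}\label{E}
\end{align}
\end{defi}

The main result of this section improves the three exponents at the cost of a fixed number of derivatives.

\begin{prop}\label{prop:decay}
There exist $d=d(\kappa)$ and an absolute constant $C_0$ with the following property. Let $n\ge0$, $0\le\sigma\le\kappa/10$ and $3\sigma<\beta\le\kappa$. If $\delta\le\Lambda\ll1$ and $M$ is large in terms of $n+d$, then
\[
\sfP_{n+d}\bigl(\Lambda;\tfrac35,\kappa,\sigma\bigr)\quad\Longrightarrow\quad\sfP_n\bigl(C\Lambda;\tfrac23-C_0\kappa,\beta,0\bigr),
\]
where $C=C(n,\kappa,\beta,\sigma)$. In the hypothesis, \eqref{C} is needed only on $B_{T/40}$, and \eqref{D} only for $R\ge2T^{1+\kappa}$.
\end{prop}

We assume the hypothesis for the rest of this section and adopt three conventions.
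\begin{itemize}
\item Every estimate also holds for the $\Gamma$-derivatives of the functions involved. Each step loses a number of derivatives that depends only on $\kappa$, and $d$ is the total loss.
\item We write the estimates for frequencies $\les1$. At higher frequencies they hold with an extra factor $\jap k^{C(\kappa)}$, which is compensated by spending $C(\kappa)+1$ more spatial derivatives.
\item Every bound carries at least one factor $\Lambda$, which we omit. By \eqref{eq:short} it suffices to prove the conclusions \eqref{A}, \eqref{B}, \eqref{C}, \eqref{E} for large $T$, and \eqref{D} for large $R$.
\end{itemize}
By \eqref{E}, Lemma~\ref{lem:mod} and Sobolev embedding in $t$, we have $\|\fm\|_{L^2\cap L^\infty(I_T)}\les T^{-\frac35}$. In particular $y$ stays small.

\subsection{Consequences of the hypothesis}

A \emph{$k$-piece} is a function $p=k^{-1}M(D)\Gamma^\alpha z$ with $M\in\calM_k$, or the conjugate of such a function. It has the size of the phase at frequency $k$. If $p$ is a $k$-piece, then $k^{-1}\nabla p$ and $\Omega p$ are sums of $k$-pieces. We abbreviate $B_{T/50}$ by ``in'' and its complement by ``out''.

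\begin{lemma}\label{lem:pieces}
Every $k$-piece satisfies, for $R\ge4T^{1+\kappa}$,
\begin{gather}
\|p\|_{L^\infty L^2}\les T^\sigma k^{-\kappa},\qquad\|p\|_{L^2L^\infty}\les T^{\sigma-\frac12}k^{-1-\kappa},\qquad\|p\|_{L^\infty L^\infty}\les T^{-\frac35},\label{eq:p1}\\
\|p\|_{L^\infty L^2({\rm in})}+\|\jap x^{-\frac12}p\|_{L^2L^2({\rm in})}\les k^{-1}T^{-\frac35},\qquad\|(|x|+k^{-1})^{-\frac12}p\|_{L^2L^\infty({\rm in})}\les T^{-\frac35},\label{eq:p2}\\
\|p\|_{L^\infty L^2(|x|>R)}\les k^{-1}R^{-\frac35}.\label{eq:p3}
\end{gather}
Moreover,
\begin{equation}\label{eq:Z}
\begin{gathered}
\|Z\|_{L^\infty L^2}\les T^\sigma,\qquad\|Z\|_{L^2L^\infty}\les T^{-\frac12+},\qquad\||Z|^2\|_{L^1L^2}\les T^{2\sigma},\\
\|Z\|_{L^\infty L^\infty}+\|Z\|_{L^\infty L^2({\rm in})}+\|\jap x^{-\frac12}Z\|_{L^2L^2({\rm in})}\les T^{-\frac35+},\qquad\|Z\|_{L^\infty L^2(|x|>R)}\les R^{-\frac12},
\end{gathered}
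\end{equation}
and, for $R'\ge T/50$,
\begin{equation}\label{eq:Gb}
\begin{gathered}
\|G\|_{L^1L^1({\rm in})}\les T^{-\frac1{10}+},\qquad\|G\|_{L^1L^1({\rm out})}\les T^\sigma,\qquad\|G\|_{L^1L^2(|x|>R')}\les T^{1+\sigma}R'^{-2},\\
\|\jap x^{\frac34}G\|_{L^2L^2}\les T^{-\frac35+},\qquad\|\jap x^{\frac54}G\|_{L^2L^2}\les T^{-\frac14+}.
\end{gathered}
\end{equation}
\end{lemma}

\begin{proof}
The kernel of $M(D)$ is $O(k^2\jap{kx}^{-20})$, so \eqref{eq:p1} follows from \eqref{A} and \eqref{B}.

For \eqref{eq:p2} we split $z_k$ at $|x|=T/40$. The inner part is controlled by \eqref{C}. For the second bound we also use Bernstein's inequality with the weight $(|x|+k^{-1})^{-\frac12}$, which varies slowly at the scale $k^{-1}$. On $B_{T/50}$ the outer part contributes $O(\jap{kT}^{-9}\|z_k\|_{L^2})$ to $p$ pointwise. By \eqref{A} this gives the same bounds with $T^{-1+}$ in place of $T^{-\frac35}$. Splitting at $R/2$ gives \eqref{eq:p3} in the same way.

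To obtain \eqref{eq:Z} we sum over $k$. For $k<T^{-1}$, respectively $k<R^{-1}$, we use the $L^2$ bound in \eqref{A} and Bernstein's inequality. In $|Z|^2$ we place the higher frequency $k_1$ in $L^1L^\infty$ and the lower frequency $k_2$ in $L^\infty L^2$. This gives $T^{2\sigma}\sum_{k_2\le k_1}k_1^{-\kappa}k_2^{1-\kappa}\les T^{2\sigma}$. Finally, \eqref{eq:Gb} follows from \eqref{eq:G}, \eqref{eq:Z}, \eqref{E} and the Cauchy-Schwarz inequality.
\end{proof}

\subsection{Admissible sources}

Let $T_j=2^{-j}T_*$ for those $j\geq0$ with $T_j\ge1$. Fix a smooth partition of unity $\zeta_j$ on $[0,T_*]$, with $\zeta_j$ supported in $I_{T_j}$ and $|\zeta_j'|\les T_j^{-1}$.

\begin{defi}\label{def:source}
A \emph{source of type $(k,T)$} is a series $\sum_iM_i(D)F_i$, with $M_i\in\calM_k$ and $F_i$ supported in $t\in I_T$, such that for $R\ge10T^{1+\kappa}$
\begin{align}
\sum_i\|\jap{kx}^{-\frac12}F_i\|_{L^1L^1}&\les T^{3\sigma}\jap{kT}^{-\frac14}+T^{-\frac1{12}},\tag{S1}\label{S1}\\
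\sum_i\min\bigl\{\|F_i\|_{L^1L^2},\|\jap x^{\frac34}F_i\|_{L^2L^2}\bigr\}&\les T^{-\frac23+},\tag{S2}\label{S2}\\
\sum_i\|M_i(D)(\mathbf 1_{|x|>R}F_i)\|_{L^1L^2}&\les R^{-\frac23+}.\tag{S3}\label{S3}
\end{align}
The same bounds are required for a large fixed number of angular derivatives.

We treat initial data as a source concentrated at $t=0$, with $T=1$, and for them we allow the bound $\log(2+k^{-1})$ in \eqref{S1}. By \eqref{eq:short}, the data $P_k\Gamma^\alpha z(0)$ are admissible in this sense.
\end{defi}

\begin{lemma}\label{lem:sum}
Suppose that $f_k$ has admissible data, and that $(\partial_t+iH)f_k$ is a sum over $j$ of sources of type $(k,T_j)$. Then $f_k$ satisfies \eqref{A}--\eqref{D} with the exponents $(\frac23-C\kappa,\beta,0)$. Moreover $\|e^{itH}f_k(t)-e^{it'H}f_k(t')\|_{L^2}\les\jap t^{-\frac23+}$ for $t'\geq t$.
\end{lemma}

\begin{proof}
The last claim follows from \eqref{S2} and Lemma~\ref{lem:freeL2}(a). Since $\beta>3\sigma$, the right-hand sides of \eqref{S1} add up to $O(k^{-\beta})$. Lemma~\ref{lem:freeL1}(a) therefore gives $\|f_k\|_{L^\infty L^2}\les k^{1-\beta}$.

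For $R\ge T$ we write $f_k=f^R+\tilde f^R$ on $I_T$. Here $f^R$ is generated by the functions $\mathbf 1_{B_{R/20}}F_i$ from the sources with $T_j\le R^{1-2\kappa}$. The remainder $\tilde f^R$ is generated by the later sources, for which we use \eqref{S2}, and by the outer parts of the earlier ones, for which we use \eqref{S3}. Lemma~\ref{lem:freeL2}(a) gives
\begin{equation}\label{eq:rem}
\|\tilde f^R\|_{L^\infty L^2}+\|\jap x^{-\frac12}\tilde f^R\|_{L^2L^2}\les R^{-\frac23+}.
\end{equation}
In the second norm, the region $|x|>T$ is controlled by the first.

Take $R=T$. Sobolev embedding in polar coordinates gives $\|f\|_{L^\infty}\les\sum_{i,l\le2}\|\jap x^{-\frac12}\nabla^i\Omega^lf\|_{L^2}$. With this and Bernstein's inequality, \eqref{eq:rem} shows that $\tilde f^T$ satisfies \eqref{B}, \eqref{C} and the $L^2L^\infty$ bound in \eqref{A}. The sources of $f^T$ precede $I_T$ by a time at least $T/5$. So Lemma~\ref{lem:freeL1}(b) gives
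\[
|f^T|\les k^{-\beta}\min\{T^{-1},kT^{-\frac23},k^2\}\quad\text{on }\R^2,\qquad|f^T|\les k^{2-\beta}\jap{kT}^{-10}\quad\text{on }B_{T/20}.
\]
This proves \eqref{A}, \eqref{B} and \eqref{C}.

Now let $R\ge T^{1+\kappa}$. If $\jap kT\ll R$, then Lemma~\ref{lem:freeL1}(c) gives $\|f^R\|_{L^\infty L^2(|x|>R)}\les k^{1-\beta}\jap{kR}^{-9}\les R^{-1+}$, and \eqref{D} follows from \eqref{eq:rem}. Otherwise $\jap k\gtrsim R^{\kappa/2}$, and \eqref{D} holds by our convention on high frequencies.
\end{proof}

\subsection{The normal form}

\begin{lemma}\label{lem:NF}
One can write $P_k\Gamma^\alpha\bfN$ as $(\partial_t+iH)J_k$ plus a sum over $j$ of sources of type $(k,T_j)$. The value $J_k(0)$ is admissible data, and
\begin{equation}\label{eq:J}
\|J_k\|_{L^\infty L^2}\les k\bigl(T^{2\sigma}(kT)^{2\kappa}\jap{kT}^{-\frac12}+T^{-\frac4{15}+}\bigr),\qquad\|J_k\|_{L^\infty L^\infty}\les T^{-\frac65+}.
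\end{equation}
If all pieces satisfy $\|p\|_{L^\infty L^\infty}\les T^{-\frac23+}$, then $\|J_k\|_{L^\infty L^2}\les T^{-\frac23+}$, and $J_k$ satisfies \eqref{C} and \eqref{D} with $s=\frac23-C\kappa$.
\end{lemma}

\begin{proof}
Fix $T=T_j$ and $\zeta=\zeta_j$. We decompose $\zeta P_k\Gamma^\alpha\bfN$. For a term $M(D)F$, condition \eqref{S1} follows from $L^1L^1$ bounds on $F$ inside and outside a ball of radius $\simeq T$. By Lemma~\ref{lem:freeL1}(a), condition \eqref{S3} follows from
\begin{equation}\label{eq:far}
\|F\|_{L^1L^1(|x|>R)}\les R^{-\frac16+}.
\end{equation}

The terms of $\bfN$ that are at least cubic have $F=O(k|Z|^3)$. By \eqref{eq:Z} their $L^1L^1$ norm is $O(kT^{0+})$ globally, $O(T^{-\frac35+})$ on the inner region, and $O(R^{-\frac12+})$ on $|x|>R$. Their $L^1L^2$ norm is $O(T^{-1+})$. Since $k\jap{kT}^{-\frac12}\les T^{-\frac12}$, they are sources of type $(k,T)$.

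\smallskip
\emph{Step 1: bilinear symbols.} The quadratic terms are bilinear Fourier multipliers in two functions $z_1,z_2$, each a $\Gamma$-derivative of $z$ or $\bar z$. Localize them to frequencies $|\xi_1|\simeq k_1$ and $|\xi_2|\simeq k_2$, say with $k_2\le k_1$. The output frequency is $\xi=\xi_1+\xi_2$, so $k\les k_1$. With $k_{\min}=\min\{k,k_2\}$ we have $kk_1k_2\simeq k_{\min}k_1^2$.

As independent variables we take $\xi_1$, at scale $k_1$, and the smaller of $\xi$ and $\xi_2$, at scale $k_{\min}$. We say that a symbol has \emph{size} $A$ if it is $O(A)$ together with all its rescaled derivatives in these variables. Expanding such a symbol in a Fourier series writes the operator as a rapidly convergent sum of terms
\[
Ak_1k_2\,M(D)(p_1p_2),
\]
where $M\in\calM_k$ and $p_i$ is a $k_i$-piece. The symbol $q$ of the quadratic part of $\bfN$ has size $k$.

Put $\nu=Tkk_1k_2$ and $\nu_*=\min\{\nu,1\}$. If $\nu\le1$ we leave the term unchanged. It is then of the form $\nu_*T^{-1}M(D)(\zeta p_1p_2)$.

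\smallskip
\emph{Step 2: the algebraic identity.} Let $\nu>1$, so that $k_1\gtrsim T^{-\frac13}$. The phase of the interaction is one of the four functions $\omega(|\xi|)\pm\omega(|\xi_1|)\pm\omega(|\xi_2|)$. Call it $\phi$, and let $\tilde\phi$ be the product of the other three. Two of the four functions have size $k_{\min}$ and the other two have size $k_1$. Hence $\tilde\phi$ has size $k_{\min}k_1^2$.

Let $e_1,e_2,e_3$ be the elementary symmetric polynomials in $|\xi|^2,|\xi_1|^2,|\xi_2|^2$. Then $e_1^2-4e_2=-4(\xi_1\wedge\xi_2)^2$. If $x_1,x_2,x_3$ denote the three values of $\omega^2$, then $\phi\tilde\phi=(\sum x_i)^2-4\sum_{i<l}x_ix_l$. As $\omega(k)^2=2k^2+k^4$,
\[
\sum x_i=2e_1+e_1^2-2e_2,\qquad\sum_{i<l}x_ix_l=4e_2+2(e_1e_2-3e_3)+e_2^2-2e_1e_3 .
\]
Expanding, we find
\begin{equation}\label{eq:key}
\phi\tilde\phi+4(2+e_1)^2(\xi_1\wedge\xi_2)^2=8(3+e_1)\,|\xi|^2|\xi_1|^2|\xi_2|^2 .
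\end{equation}
The symbol $\xi_1\wedge\xi_2$ has size $k_{\min}k_1$. Multiply \eqref{eq:key} by $q$ and divide by the right-hand side. This gives
\[
q=\phi\,q'+(\xi_1\wedge\xi_2)\,q'',
\]
where $q'$ has size $(k_1k_2)^{-1}$ and $q''$ has size $(k_1^2k_2)^{-1}$.

The second part produces terms $M(D)F$ with
\[
F=\frac\zeta{k_1}(\partial_1p_1\partial_2p_2-\partial_2p_1\partial_1p_2)=\frac\zeta{k_1r}(\partial_rp_1\,\Omega p_2-\Omega p_1\,\partial_rp_2).
\]
By these two expressions, $|F|$ is bounded by $(|x|+k_2^{-1})^{-1}$ times a sum of products of pieces.

For the first part we use \eqref{eq:z}. It equals $(\partial_t+iH)$ applied to terms $M(D)(\zeta p_1p_2)$, plus terms $M(D)(\zeta'p_1p_2)$, plus terms $M(D)(\zeta p_1n_2)$ and $M(D)(\zeta n_1p_2)$. Here, up to conjugation,
\[
n_i=k_i^{-1}M_i(D)\Gamma^{\alpha_i}(\bfN+\bfG),\qquad M_i\in\calM_{k_i}.
\]
We let $J_k$ be the sum of the terms $M(D)(\zeta p_1p_2)$ over $k_1$, $k_2$ and $j$.

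The sums over $k_1$ and $k_2$ are carried out with
\begin{equation}\label{eq:sum}
\nu_*^{\frac13}k_1^{-1}\les T^{\frac13},\qquad\sum_{k_1,k_2}\nu_*^{\frac23}(k_1k_2)^{-\kappa}\le\sum_{k_1,k_2}\nu^{2\kappa}(k_1k_2)^{-\kappa}\les(kT)^{2\kappa}.
\end{equation}

\smallskip
\emph{Step 3: the remaining quadratic terms.} Each of them is bounded by $\nu_*F$, where
\[
F=\bigl(T^{-1}+(|x|+k_2^{-1})^{-1}\bigr)|p_1||p_2| .
\]
On the outer region the weight is $O(T^{-1})$. So \eqref{eq:p1} and \eqref{eq:p3} give
\begin{gather*}
\|F\|_{L^1L^1({\rm out})}\les T^{2\sigma}(k_1k_2)^{-\kappa},\qquad\|F\|_{L^1L^2({\rm out})}\les T^{2\sigma-1}k_1^{-1}(k_1k_2)^{-\kappa},\\
\|F\|_{L^1L^1(|x|>R)}\les T^\sigma R^{-\frac12}k_1^{-1}k_2^{-\kappa}.
\end{gather*}
On the inner region, \eqref{eq:p1} and \eqref{eq:p2} show that
\[
\|(|x|+k_2^{-1})^{-\frac12}p_2\|_{L^2L^2({\rm in})}\les T^\sigma k_2^{-\kappa}\min\bigl\{(k_2T)^{\frac12},k_2^{-1}T^{-\frac35}\bigr\}\le T^{\sigma+\frac2{15}}k_2^{-\kappa}.
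\]
Also $T^{-\frac12}p_2$ is $O(T^\sigma k_2^{-\kappa})$ in $L^2L^2$ and $O(T^{-\frac35})$ in $L^2L^\infty$. We give the square root of the weight to each factor and use \eqref{eq:p2}. This yields
\[
\|F\|_{L^1L^1({\rm in})}\les T^{\sigma-\frac7{15}}k_1^{-1}k_2^{-\kappa},\qquad\|F\|_{L^1L^2({\rm in})}\les T^{-\frac65}k_1^{-1}.
\]
By \eqref{eq:sum}, these five bounds give \eqref{S1}, \eqref{S2} and \eqref{eq:far}.

\smallskip
\emph{Step 4: the terms with $n_i$.} Here $\nu_*=1$ and $k_1\gtrsim T^{-\frac13}$. Each $n_i$ is a sum of terms $M_i(D)O(|Z|^2)$ and $k_i^{-1}M_i(D)G$. The operator $k_i^{-1}M_i(D)$ is bounded from $L^1$ to $L^2$ and from $L^2$ to $L^\infty$. By \eqref{eq:Z} and \eqref{eq:Gb},
\[
\|n_i\|_{L^1L^2}\les T^{2\sigma}.
\]
Moreover $n_i=n_i'+n_i''$, where $n_i''$ comes from the inner part of $G$, and
\[
\|n_i'\|_{L^1L^\infty}\les T^{-1+},\qquad\|n_i''\|_{L^1L^2}\les T^{-\frac1{10}+}.
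\]
Since $k_1T\gtrsim T^{\frac23}$, the tails of the kernel of $M_1(D)$ at distance $\gtrsim T$ are negligible. Hence
\[
\|n_1\|_{L^1L^2(B_{T/100})}\les T^{-\frac1{10}+},\qquad\|n_1\|_{L^1L^2(|x|>R)}\les R^{-\frac12+}+k_1^{-1}T^{1+\sigma}R^{-2}\les R^{-\frac12+}.
\]
Let $F$ be $p_1n_2$ or $n_1p_2$. On the inner and far regions we use the smallness of the factor with frequency $k_1$. Up to the factor $(k_1k_2)^{-\kappa}$ we obtain
\begin{gather*}
\|F\|_{L^1L^1}\les T^{3\sigma},\qquad\|F\|_{L^1L^1(B_{T/100})}\les T^{-\frac1{10}+},\qquad\|F\|_{L^1L^1(|x|>R)}\les R^{-\frac16+},\\
\|F\|_{L^1L^2}\les T^{-1+}+T^{-\frac35}T^{-\frac1{10}+}\les T^{-\frac23+}.
\end{gather*}
By \eqref{eq:sum}, these terms also form a source of type $(k,T)$.

\smallskip
\emph{Step 5: the correction $J_k$.} For $k_1\gtrsim T^{-\frac13}$ and each $t\in I_T$, Lemma~\ref{lem:pieces} gives, up to the factor $(k_1k_2)^{-\kappa}$,
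\[
\|p_1p_2\|_{L^1}\les T^{2\sigma},\qquad\|p_1p_2\|_{L^1({\rm in})}\les T^{-\frac4{15}+},\qquad\|p_1p_2\|_{L^1(|x|>R)}\les R^{-\frac16+},
\]
and $\|p_1p_2\|_{L^\infty}\les T^{-\frac65}$. Lemma~\ref{lem:freeL1}(a) and \eqref{eq:sum} now give \eqref{eq:J} and the admissibility of $J_k(0)$.

Suppose finally that $\|p_2\|_{L^\infty L^\infty}\les T^{-\frac23+}$. We have $\|p_1\|_{L^\infty L^2}+\|\jap x^{-\frac12}p_1\|_{L^2L^2}\les T^{0+}$. The operators $M(D)$ are uniformly bounded on $L^2(\jap x^{-1}dx)$, because $\jap x^{-1}$ is an $A_2$ weight. Therefore
\[
\|J_k\|_{L^\infty L^2}+\|\jap x^{-\frac12}J_k\|_{L^2L^2}\les T^{-\frac23+}.
\]
This gives \eqref{C}, and it gives \eqref{D} if $T>R^{1-2\kappa}$. Otherwise we split $p_1p_2$ at $|x|=R/20$. We then use Lemma~\ref{lem:freeL1}(a) for the outer part, and Lemma~\ref{lem:freeL1}(c) with $\tau=0$ for the inner part.
\end{proof}

For each $\alpha$, define $z^{\rm f}=e^{-itH}\Gamma^\alpha z(0)+\calR\Gamma^\alpha\bfN$, so that $\Gamma^\alpha z=z^{\rm f}+\calR\Gamma^\alpha\bfG$. Lemma~\ref{lem:sum} applies to $\sfR(P_kz^{\rm f}-J_k)$. We use \eqref{C} for this function on $B_{T/20}$ and \eqref{A} outside, and the $L^\infty$ bound in \eqref{eq:J} for $J_k$. For $k<T^{-1}$ we use the $L^2$ bounds and Bernstein's inequality instead. This gives
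\begin{equation}\label{eq:zf}
\|\jap x^{-\frac54}\sfR z^{\rm f}\|_{L^2L^2}\les T^{-\frac23+}.
\end{equation}

\subsection{Improved local decay}

\begin{lemma}\label{lem:local}
One has $\|\jap x^{-\frac54}|\eps|_0\|_{L^2L^2}\les T^{-\frac23+}$.
\end{lemma}

\begin{proof}
It suffices to prove this on $[T/2,T]$. Let $\zeta=\zeta_0(t/T)$, where $\zeta_0\in C_c^\infty((\frac14,2))$ equals $1$ on $[\frac12,1]$. We only consider times $t\le T$. Define a parametrix $v^\flat$ by
\[
\fz(v^\flat)=\zeta\tau_yz-\calR(\zeta\tau_y\bfG),\qquad\int_{B_1}\Im v^\flat\,dx=0 .
\]
Then
\[
\fz(v^\flat)=\tau_y\bigl(\zeta z^{\rm f}+[\zeta,\calR]\bfG\bigr)+(\tau_y\calR-\calR\tau_y)(\zeta\bfG).
\]
The first term is estimated by \eqref{eq:zf}. By \eqref{eq:Gb}, $\jap x^{\frac54}G$ is bounded in $L^2([0,T]\times\R^2)$, so Lemma~\ref{lem:freeL2}(c) bounds the commutator by $T^{-\frac23}$.

In the last term we may replace $y$ by $y-y(T)$, since constant translations commute with $\calR$. On $I_T$ this function and its derivatives are $O(T^{-\frac1{10}})$. By \eqref{eq:Gb} and Lemma~\ref{lem:freeL2}(a), the last term is therefore $O(T^{-\frac1{10}}T^{-\frac35+})$.

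The $\Gamma$-derivatives are treated in the same way, because $\Gamma$ commutes with $\calR$ on functions that vanish near $t=0$. Hence, at each level $n'$ under consideration,
\begin{equation}\label{eq:vflat}
\|\jap x^{-\frac54}[v^\flat]_{n'}\|_{L^2L^2}\les T^{-\frac23+}.
\end{equation}
By Poincar\'e's inequality this also controls $\Im v^\flat$ on $B_4$. By \eqref{eq:v},
\[
(\partial_t-\calL_0)v^\flat=\zeta'v+\zeta\bigl(N(v)+\dot y\cdot\nabla v\bigr)+ic(t)
\]
for a real function $c$. Since $v=0$ on $B_1$, averaging over $B_1$ shows that $c$ obeys the bound \eqref{eq:vflat} in $L^2(I_T)$.

Now put
\[
w=\zeta(\chi\eps+Vv)-\chi^cVv^\flat,\qquad F=(\partial_t-\calL)w-\zeta(\dot y\cdot\nabla V-i\dot\gamma V)+icV .
\]
On $B_1$ we have $w=\zeta\eps$, so $w(t)\in X^\perp$. For $r\ge2$ the terms without spatial decay cancel, and \eqref{eq:LW} and \eqref{eq:v} give
\[
F=V(\calW v^\flat+\zeta g').
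\]
The function $\chi\eps+Vv$ differs from $\eps$ by quadratic terms. So on $B_2$, by \eqref{eq:eps}, $F$ consists of terms linear in $v^\flat$, $c$ or $\zeta'\eps$, and of terms at least quadratic in $(\eps,\dot y,\dot\gamma)$. By \eqref{E} and \eqref{eq:Z}, the quadratic terms, $\zeta g'$, and the terms with $\zeta'$ are all $O(T^{-1})$ in the norm below. With \eqref{eq:W} and \eqref{eq:vflat} we conclude that
\[
\|\jap x^{\frac34}|F|_{n'-2}\|_{L^2L^2}\les T^{-\frac23+}.
\]
Proposition~\ref{prop:LED} gives the same bound for $\jap x^{-\frac34}|w|_{n'-2}$. Adding back $\chi^cVv^\flat$ proves the lemma.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:decay}]
Lemma~\ref{lem:local} gives \eqref{E}. With \eqref{eq:G} and Lemma~\ref{lem:mod} it also gives $\|\jap x^{\frac34}G\|_{L^2L^2}\les T^{-\frac23+}$. Together with \eqref{eq:Gb}, this shows that $\zeta_jP_k\Gamma^\alpha\bfG$ is a source of type $(k,T_j)$. So Lemma~\ref{lem:sum} applies to $z_k-J_k$.

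By \eqref{eq:J}, $J_k$ satisfies \eqref{A} with exponent $\beta$ and no growth in $T$. It also satisfies \eqref{B} with $s=\frac23$. To see this, use the $L^\infty$ bound in \eqref{eq:J} if $k\ge T^{-\frac12}$, and the $L^2$ bound with Bernstein's inequality otherwise. Thus $z_k$ satisfies \eqref{A} and \eqref{B} with the improved exponents. The last part of Lemma~\ref{lem:NF} now applies and gives \eqref{C} and \eqref{D}.
\end{proof}

\section{High order energy estimates}\label{sec:energy}

Let $N$ be a multiple of $4$ that is large compared with $d$, and put $n_0=3N/4$.

\begin{prop}\label{prop:energy}
Suppose that $\sfP_{n_0}(\Lambda;\frac35,\kappa,0)$ holds with $\delta\le\Lambda\le\delta^{\frac23}\ll1$. Then $\||\eps|_N(t)\|_{L^2}\les\delta\jap t$ on $[0,T_*]$.
\end{prop}

\begin{proof}
We apply Proposition~\ref{prop:decay} with $\sigma=0$ and $\beta=\min\{\kappa,(2N+2)^{-1}\}$. Define
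\[
l(t)=\|\jap x^{-2}|\eps|_{N/2+4}\|_{L^\infty},\qquad f_1(t)=\|\nabla Z\|_{W^{2,\infty}}+l(t),\qquad f_2(t)=\||\eps|_{N/2+4}\|_{L^\infty}.
\]
Summing \eqref{A}, \eqref{B} and \eqref{C} over $k$ and using \eqref{E}, we find
\begin{equation}\label{eq:f}
\int_0^{T_*}l\,dt\les\Lambda,\qquad\int_{I_T}f_1\,dt\les\Lambda,\qquad\int_{I_T}f_2\,dt\les\Lambda T^\beta,\qquad f_2+\||\eps|_{N/2+4}\|_{L^2}\les\Lambda .
\end{equation}
Let $E_n=\sum_{j+j'\le n}\|\partial_t^j\Omega^{j'}\eps\|_0$. For $1\le n\le N$, Leibniz' rule and Lemma~\ref{lem:mod} give $\||\calQ|_{n-1}\|_{L^2}\les\Lambda\||\eps|_n\|_{L^2}$. Lemma~\ref{lem:ell} and interpolation then yield
\begin{equation}\label{eq:En}
\||\eps|_n\|_{L^2}\les E_n,\qquad\||\eps|_{n-1,1}\|_{L^2}\les E_n^{\frac12}E_{n-1}^{\frac12}.
\end{equation}

\smallskip
\emph{Step 1: the commuted equation.} Let $w=\partial_t^j\Omega^{j'}\eps$ with $1\le j+j'\le n$. Then $w\in X^\perp$ and
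\[
\partial_tw=\calL_\eps w+e+\mathcal F,\qquad e\in\calK,\quad\|e\|_0\les\fm_n .
\]
Here $\calL_\eps$ is $\calL$ plus the linearization of $\calQ$ in $\eps$. The remainder $\mathcal F$ contains only derivatives $\partial_t^i\Omega^{i'}\eps$ with $i+i'\le n-1$. By \eqref{eq:Q}, the phase $\varphi$ enters it for $r\ge2$ only through $\nabla\varphi$.

In each product we place all factors but the most differentiated one in $L^\infty$. If the most differentiated factor is a modulation parameter, we use the second bound of Lemma~\ref{lem:mod}. With \eqref{eq:En} this gives
\begin{equation}\label{eq:F}
\|\mathcal F\|_0\les f_2E_n^{\frac12}E_{n-1}^{\frac12}+l\,(E_n+\Lambda),\qquad\fm_n\les l\,(1+E_n).
\end{equation}

\smallskip
\emph{Step 2: a modified energy.} Let $\Phi_\eps=(\partial_\eps\Phi)(x,\eps)$. It equals $1$ on $B_1$ and $e^\ell$ outside $B_2$. Put $\varrho=\rho^2e^{2a}$ and $\mathbf j=\varrho(\nabla\theta+\nabla\varphi)$. With $h=w/V$, define
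\[
\calE_\eps(w)=\calE(w)+\int(|\Phi_\eps|^2-1)\rho^2|\nabla h|^2+\int\chi^c\Bigl(2(\varrho^2-\rho^4)h_1^2+4h_1(\mathbf j-\rho^2\nabla\theta)\cdot\nabla h_2\Bigr).
\]
The form $\calE_\eps-\calE$ has norm $O(\Lambda)$ on $X$. Hence $\calE_\eps(w)\simeq\|w\|_0^2$ on $X^\perp$, and $|\calE_\eps(e,w)|\les\Lambda\fm_n\|w\|_0$. We claim that
\begin{equation}\label{eq:claim}
\bigl|(\partial_t\calE_\eps)(w)+2\calE_\eps(\calL_\eps w,w)\bigr|\les f_1\|w\|_0^2 .
\end{equation}
The part of $\calL_\eps$ that contains $(\dot y,\dot\gamma)$ is the vector field $\dot y\cdot\nabla$ plus a term of order zero, and it acts as $h\mapsto\dot y\cdot\nabla h$ for $r\ge2$. After an integration by parts it contributes $O(\fm_0\|w\|_0^2)$, so we drop it.

The left-hand side of \eqref{eq:claim} is the quadratic form of a symmetric differential operator $\mathcal T$, which vanishes when $\eps=0$. We check that $\mathcal T$ has order two. As $\Phi$ is holomorphic in $\eps$,
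\[
\calL_\eps w=i|\Phi_\eps|^{-2}\dv\bigl(|\Phi_\eps|^2\nabla w\bigr)-2\nabla(\arg\Phi_\eps)\cdot\nabla w+\text{terms of order zero}.
\]
The principal part of $\calE_\eps$ is $\int|\Phi_\eps|^2|\nabla w|^2$. The first term of $\calL_\eps$ is skew-adjoint for the weight $|\Phi_\eps|^2$, and the second is a real vector field. So neither produces terms of order three or four. Up to terms of order zero, the first order part of $\calE_\eps$ has the form $\langle iw,\mathbf c\cdot\nabla w\rangle$ with $\mathbf c$ real, and its commutator with $i\Delta$ has order two.

We may therefore localize with a quadratic partition of unity subordinate to $B_4$ and $\{r>3\}$. On $B_4$ the coefficients of $\mathcal T$ are $O(l)$, which is acceptable. For $r>2$ the density of $\calE_\eps$ is $\varrho|\nabla h|^2+2\varrho^2h_1^2+4h_1\mathbf j\cdot\nabla h_2$, and $\dot h=\calL_\eps w/V$ satisfies
\[
\varrho\dot h_1=-\dv(\varrho\nabla h_2)-2\mathbf j\cdot\nabla h_1,\qquad\varrho\dot h_2=\dv(\varrho\nabla h_1)-2\mathbf j\cdot\nabla h_2-2\varrho^2h_1 .
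\]
So for $w$ supported in $\{r>2\}$,
\[
\langle\mathcal Tw,w\rangle=\int\Bigl(\partial_t\varrho\,|\nabla h|^2+2\partial_t(\varrho^2)h_1^2+4h_1\partial_t\mathbf j\cdot\nabla h_2-4(\dv\mathbf j)\,h_1\dot h_2\Bigr).
\]
We integrate by parts once in the last term. The coefficients $\partial_t\varrho$, $\partial_t\mathbf j$, $\dv\mathbf j$ and $\nabla\dv\mathbf j$ are all $O(f_1)$. Indeed, by \eqref{eq:v} each of their terms contains a spatial derivative of $Z$ or a coefficient $O(r^{-2})$. This proves \eqref{eq:claim}.

\smallskip
\emph{Step 3: Gronwall's inequality.} For $\eps$ itself, \eqref{eq:eps} and \eqref{eq:f} give $|\frac d{dt}\calE(\eps)|\les\|\calQ\|_0\|\eps\|_0\les\Lambda^2f_2$. Let $\mathbf E_n\simeq E_n^2$ be the sum of $\calE(\eps)$ and of the $\calE_\eps(w)$ for $1\le j+j'\le n$. From \eqref{eq:F}, \eqref{eq:claim} and Young's inequality,
\[
\frac d{dt}\mathbf E_n\les\bigl(f_1+\jap t^{-\beta}f_2\bigr)\mathbf E_n+\jap t^{3\beta}f_2\,\mathbf E_{n-1}+\Lambda^2f_2 .
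\]
By \eqref{eq:f}, the Gronwall factor between the times $s\le t$ is $O((\jap t/\jap s)^{C\Lambda})$. We may assume $C\Lambda\le\beta$, and we have $\Lambda^3\le\delta^2$. Induction on $n$ gives $\mathbf E_n\les\delta^2\jap t^{4(n+1)\beta}$. Since $4(N+1)\beta\le2$, the proposition follows from \eqref{eq:En}.
\end{proof}

\section{Proof of Theorem~\ref{thm:main}}\label{sec:proof}

Given $\eta$, we choose $\kappa\ll\min\{\eta,1\}$, which determines $d$. We then take $N$ so large that
\[
\vartheta:=\frac d{N/4-10}\le\frac\kappa{20}.
\]
Finally we choose $M$, a large constant $K$, and $\delta_0$, in this order. Below, $C$ is independent of $K$.

\smallskip
\noindent\underline{Closing the bootstrap.}
Assume that $\sfP_{n_0}(K\delta;\frac58,\frac\kappa2,0)$ holds on $[0,T_*]$. By \eqref{eq:short} this is true for $T_*=4$, with room to spare. The best constant in this property depends continuously on $T_*$, because $\Gamma^\alpha Z$ is continuous in time with values in $\jap x^{-2}L^\infty$.

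By Proposition~\ref{prop:energy} and Lemma~\ref{lem:mod}, $\|\Gamma^\alpha z\|_{L^\infty L^2}\le C\delta T$ for $|\alpha|<N$. Let $\mathcal N$ be one of the norms in \eqref{A}--\eqref{D}, and let $A$ be its assumed bound. Mollify the derivatives $\Gamma^\alpha P_kz$, $|\alpha|\le n_0$, in $t$, $x$ and $\theta$ at a scale $\varsigma\le1$, using one-sided kernels near the ends of $I_T$. For $|\alpha|\le n_0+d$ this gives
\[
\mathcal N(\Gamma^\alpha P_kz)\le C\varsigma^{-d}A+C\varsigma^{N/4-10-d}\,\delta T^{\frac32},
\]
where the radii in \eqref{C} and \eqref{D} change by at most $1$. We also have the trivial bound $C\delta T^{\frac32}$. Optimizing in $\varsigma$ yields
\[
\mathcal N(\Gamma^\alpha P_kz)\le CA^{1-\vartheta}(\delta T^{\frac32})^\vartheta .
\]
Standard Sobolev interpolation gives the same for \eqref{E}. Since $\vartheta\le\kappa/20$, we obtain
\[
\sfP_{n_0+d}\bigl(CK^{1-\vartheta}\delta;\tfrac35,\kappa,\tfrac\kappa{10}\bigr),
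\]
with the radii allowed in Proposition~\ref{prop:decay}. Here \eqref{B} for $k<T^{-1}$ is deduced from \eqref{A} and Bernstein's inequality.

Proposition~\ref{prop:decay} with $\beta=\kappa/2$ now gives
\begin{equation}\label{eq:final}
\sfP_{n_0}\bigl(CK^{1-\vartheta}\delta;\tfrac23-C_0\kappa,\tfrac\kappa2,0\bigr).
\end{equation}
For large $K$ this strictly improves the assumption. From now on implicit constants may depend on $K$.

Since $\varphi+\gamma$ vanishes at infinity, it is the sum of its Littlewood-Paley pieces. Using \eqref{B} for $k\ge T^{-1}$ and \eqref{A} for $k<T^{-1}$, we get $\|\varphi+\gamma\|_{L^\infty}\les\delta\jap t^{-\frac23+}$. As $\varphi=0$ on $B_1$, this also bounds $\gamma$. With \eqref{B}, \eqref{E} and Sobolev embedding, it follows that
\begin{equation}\label{eq:sup}
\|\Psi(t)-V(\cdot-y(t))\|_{L^\infty}\les\delta\jap t^{-\frac23+}.
\end{equation}
Lemma~\ref{lem:mod} and \eqref{E} give $\|\fm_0\|_{L^1(I_T)}\les\delta T^{-\frac16+}$, so $|y|\les\delta$. Hence $\|\Psi-V\|_{L^\infty}\les\delta$, and both the solution and its decomposition extend beyond $T_*$. By continuity, \eqref{eq:final} holds on $[0,\infty)$. Moreover $y(t)$ has a limit $y_\infty$ with $|y_\infty|\les\delta$.

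\smallskip
\noindent\underline{The rate of convergence of the center.}
Summing \eqref{C} over $k$ as in Lemma~\ref{lem:pieces}, and using \eqref{E}, we get
\begin{equation}\label{eq:in}
\||\eps|_0\|_{L^\infty L^2(B_{T/50})}+\|\jap x^{-\frac12}|\eps|_0\|_{L^2L^2(B_{T/50})}\les\delta T^{-\frac23+}.
\end{equation}
Let $T$ be large and $e_j=\chi(100x/T)\partial_jV$. Multiply \eqref{eq:eps} by $i$ and pair with $e_j$. Since $\langle V,e_j\rangle=0$ by parity,
\[
\sum_{j'}\dot y_{j'}\langle i\partial_{j'}V,e_j\rangle=\frac d{dt}\langle i\eps,e_j\rangle-\langle\eps,Se_j\rangle-\langle i\calQ,e_j\rangle .
\]
The matrix on the left is antisymmetric. Its off-diagonal entries tend to $\pm\int\det\nabla V=\pm\pi$, so it is uniformly invertible. We estimate the three terms on the right.

For $r\ge2$, the integrand of $\langle i\eps,e_j\rangle$ is $O(r^{-1}|a|+r^{-3}|\varphi|)$. By \eqref{eq:in} and Hardy's inequality, $\langle i\eps,e_j\rangle=O(\delta T^{-\frac23+})$ on $I_T$.

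The function $Se_j$ is $O(T^{-3})$ and is supported where $r\simeq T$, and $Se_j/V$ has mean zero on circles. Poincar\'e's inequality on circles gives $|\langle\eps,Se_j\rangle|\les T^{-1}\||\eps|_0\|_{L^2(B_{T/50})}$.

Finally, $|\langle i\calQ,e_j\rangle|\les\int_{B_{T/50}}\jap x^{-1}(|\eps|_0+\fm_0)|\eps|_0\,dx$.

Integrating in time and using \eqref{eq:in}, we find $|y(t)-y(t')|\les\delta T^{-\frac23+}$ for $t,t'\in I_T$. Therefore
\begin{equation}\label{eq:y}
|y(t)-y_\infty|\les\delta\jap t^{-\frac23+}.
\end{equation}
Together with \eqref{eq:sup}, this proves (i).

\smallskip
\noindent\underline{Scattering.}
By Lemmas~\ref{lem:sum} and~\ref{lem:NF}, each $e^{itH}P_kz(t)$ converges in $L^2$, with error $O(\delta\jap k^{-1}\jap t^{-\frac23+})$. For $k<\jap t^{-1}$ we use \eqref{A} instead. Summing over $k$, we obtain $z_+\in L^2$ with
\[
\|z(t)-e^{-itH}z_+\|_{L^2}\les\delta\jap t^{-\frac23+}.
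\]
Let $h_+$ be a free Bogoliubov wave with $\fz(h_+(t))=e^{-itH}z_+$. For $r\ge2$,
\[
\tau_y|\Psi|^2=\rho^2(1+2b),\qquad\tau_yj(\Psi)=\rho^2(1+2b)(\nabla\theta+\nabla\varphi).
\]
Hence the function $\tau_y|\Psi|^2-|V|^2-2b$, its gradient, and $\tau_yj(\Psi)-j(V)-\nabla\varphi$ are all $O(\jap x^{-1}|\eps|_0+|\eps|_0^2)$ on $\R^2$. By \eqref{eq:final} and \eqref{eq:in}, this is $O(\delta\jap t^{-\frac23+})$ in $L^2$.

Since $\nabla|V|^2\in H^1$ and $\nabla j(V)\in L^2$, \eqref{eq:y} allows us to replace $V(\cdot-y(t))$ by $V_\infty$. This proves (ii).\qed

\appendix

\section{Estimates for the free flow}\label{app:free}

We use the bounds $\sqrt2\le\omega'(k)\les\jap k$ and $\omega''(k)\simeq k/\jap k$.

\begin{lemma}\label{lem:freeL2}
The following estimates hold with norms taken over $[0,\infty)\times\R^2$.
\begin{enumerate}[(a)]
\item One has
\[
\|\sfR\calR F\|_{L^\infty L^2}+\|\jap x^{-\frac12-\kappa}\sfR\calR F\|_{L^2L^2}\les\min\bigl\{\|F\|_{L^1L^2},\|\jap x^{\frac34}F\|_{L^2L^2}\bigr\}.
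\]
The same norms of $e^{-itH}f$ are $O(\|f\|_{L^2})$.
\item The operators $\jap x^{-\frac34}\sfR(\pm H-\lambda)^{-1}\jap x^{-\frac34}$ are bounded on $L^2$, uniformly in $\Im\lambda>0$.
\item If $\zeta=\zeta_0(t/T)$ with $\zeta_0\in C_c^\infty(\R)$ and $T\ge1$, then
\[
\|\jap x^{-\frac54}\sfR[\zeta,\calR]F\|_{L^2L^2}\les T^{-\frac23}\|\jap x^{\frac54}F\|_{L^2L^2}.
\]
\end{enumerate}
\end{lemma}

\begin{proof}
Split the frequency plane into four sectors, in each of which $|\partial_{\xi_j}\omega|\gtrsim1$ for one $j$. Plancherel's theorem in $t$ and in the other spatial variable gives
\[
\|e^{-itH}f\|_{L^2(\R\times B_R)}\les R^{\frac12}\|f\|_{L^2}.
\]
This bound, its dual and Minkowski's inequality give all of (a), except for the estimate between the two weighted spaces.

For that estimate, split $\sfR\calR=\sum_\tau\calR_\tau$ smoothly according to $t-s\simeq\tau$, with $\tau$ dyadic and with a first piece covering $t-s\les1$. The first piece is bounded on $L^2L^2$. For the other pieces, write the cut-off in $t-s$ as a Fourier integral. Then $\calR_\tau$ is an average of compositions of the bound above with its dual, conjugated by characters in time. So for $R,R'\ge1$ it maps $L^2L^2(B_{R'})$ to $L^2L^2(B_R)$ with norm $O((RR')^{\frac12})$.

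Let $R_*=\max\{R,R'\}$. If $\tau\gg R_*$, non-stationary phase bounds the kernel of $\calR_\tau$ on $B_R\times B_{R'}$ by $\sum_kk^2\jap{k\tau}^{-10}\les\tau^{-2}$. The norm is then $O(RR'/\tau)$. In all cases it is at most a constant times
\begin{equation}\label{eq:Rtau}
(RR')^{\frac12}\min\{1,R_*/\tau\}.
\end{equation}
Summing over $\tau$ and over dyadic $R,R'$ completes the proof of (a). The same argument applies with the factor $e^{-(t-s)\Im\lambda}$ inserted, and with $-H$ in place of $H$. Taking the Fourier transform in time gives (b).

For (c), expand $\zeta_0$ in a Fourier integral with variable $\varsigma$. Up to a character in $t$, the commutator multiplies the kernel by $1-e^{-i\varsigma(t-s)/T}$. This improves \eqref{eq:Rtau} by the factor $\jap\varsigma\min\{1,\tau/T\}$. Now
\[
\sum_\tau\min\{1,\tau/T\}\min\{1,R_*/\tau\}\les(R_*/T)^{\frac23},
\]
and the sums over $R,R'$ converge because $\frac12+\frac23<\frac54$.
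\end{proof}

\begin{lemma}\label{lem:freeL1}
Let $M\in\calM_k$, $\tau\ge0$, and $A=\sum_{j\le100}\|\jap{kx}^{-\frac12}\Omega^jF\|_{L^1}$. Up to fixed powers of $\jap k$, the following hold.
\begin{enumerate}[(a)]
\item $\|M(D)F\|_{L^2}\les kA$.
\item If $F$ is supported in $B_{\tau/2}$, then
\[
|e^{-i\tau H}M(D)F(x)|\les k^2\jap{k\tau}^{-\frac12}\jap{k^3\tau}^{-\frac12}A\les\min\{\tau^{-1},k\tau^{-\frac23},k^2\}A .
\]
For $|x|\le\tau/2$ the bound improves to $k^2\jap{k\tau}^{-10}A$.
\item If $F$ is supported in $B_{|x|/2}$ and $|x|\gg\jap k\tau$, then $|e^{-i\tau H}M(D)F(x)|\les k^2\jap{kx}^{-10}A$.
\end{enumerate}
\end{lemma}

\begin{proof}
Write $F$ as a superposition of its restrictions to the circles $|x'|=R$. Stationary phase and Sobolev embedding on the circle give
\[
M(\xi)\hat F(\xi)=\sum_\pm\int_0^\infty e^{\pm iR|\xi|}M_{R,\pm}(\xi)\,d\mu(R),
\]
where $M_{R,\pm}\in\calM_k$ uniformly and $\mu$ has total mass $O(A)$. This gives (a). For (b) and (c) it remains to estimate
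\[
\int e^{i(x\cdot\xi-\tau\omega(|\xi|)\pm R|\xi|)}M_{R,\pm}(\xi)\,d\xi .
\]
If $|x|,R\le\tau/2$, the radial derivative of the phase has size $\gtrsim\tau$, since $\omega'\ge\sqrt2$. In case (c) it has size $\gtrsim|x|$. In both situations we integrate by parts in $|\xi|$.

If $|x|\ge\tau/2$, stationary phase in the angle of $\xi$ gains $\jap{k\tau}^{-\frac12}$. The second derivative of the remaining radial phase is $-\tau\omega''$, so van der Corput's lemma gains $\jap{k^3\tau}^{-\frac12}$.
\end{proof}

\end{document}
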